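\documentclass[reqno,a4paper,12pt]{amsart}
\usepackage{amssymb,array,a4wide}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\HP}{\mathbb{HP}}
\newcommand{\fgl}{\mathfrak{gl}}
\newcommand{\fso}{\mathfrak{so}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eK}{\mathcal{K}}
\newcommand{\ip}[1]{\left<#1\right>}
\newcommand{\nord}[1]{\mathopen{:}#1\mathclose{:}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\scal}{scal}
\begin{document}
\title[Optimal weak pinching]{Optimal weak pinching for the Betti numbers of a riemannian manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
  We determine, in every dimension $n\geq5$ and every degree $p$, the
  largest angle between the curvature operator and the identity which
  forces the $p$th Betti number of a closed manifold to vanish.  The
  borderline geometry is the product $S^p\times S^{n-p}$ of spheres of
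  equal radii.  We also prove the conjecture of B\"ohm and Wilking on
  the second best Einstein metric for those manifolds whose universal
  cover is not a rational homology sphere.
\end{abstract}
\maketitle

\section{Introduction}
\label{sec:intro}

The curvature operator $R$ of a round sphere is a multiple of the
identity, and a riemannian manifold is said to be weakly pinched when
$R$ makes a small angle with the identity; that is, when
$\scal\geq c|R|$ for a large enough constant $c$.  Here and below $|R|$
is the Hilbert--Schmidt norm of $R$ as an operator on $2$-forms.  Huisken
\cite{Huisken} showed that the Ricci flow takes a sufficiently pinched
metric to one of constant curvature, and Margerin \cite{Margerin} proved
that in dimension four the critical angle is the one shared by $\CP^2$
and the cylinder $S^1\times S^3$.  In any dimension the first Betti
number becomes nonzero at the angle of the cylinder.  The purpose of
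this paper is to find the angle at which each of the other Betti numbers
does.

The closest earlier work is that of Bour and Carron \cite{BC}, who
extended the four-dimensional theorems of Gursky \cite{Gursky}.  They
bound the curvature term of the Bochner formula on $p$-forms by the
norms of the Weyl and trace-free Ricci tensors.  Their estimate is
attained only in degrees one and two and for $3$-forms in dimension
six, and in the middle degree its constant grows exponentially with $n$.
Vanishing theorems in terms of the lowest eigenvalues of $R$, which is a
hypothesis of a different kind, are proved in \cite{GM,PW,Wink}.

Throughout, $M$ is a closed connected riemannian manifold of dimension
$n\geq5$.  For a degree $p$ we put $q=n-p$ and
\begin{equation*}
  d_p=\binom p2+\binom q2~.
\end{equation*}
Our main result is the following.
\begin{itemize}
\item[\textbf{(A)}] \emph{Let $1\leq p\leq n/2$ and suppose that at every point
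  \begin{equation}
    \label{eq:pinch}
    \scal\geq2\sqrt{d_p}\,|R|~.
  \end{equation}
  Then $b_k(M)=0$ for all $p\leq k\leq n-p$, unless $M$ is flat or is
  locally isometric to a product $S^p\times S^q$ of round spheres of
  equal radii.}
\end{itemize}
The curvature operator of this product is a multiple of a projection of
rank $d_p$.  It therefore gives equality in \eqref{eq:pinch}, and the
constant is optimal for every $n$ and $p$.  The restriction on the
dimension is needed, since $\CP^2$ satisfies \eqref{eq:pinch} strictly
for $p=2$.

For Einstein metrics one expects more.  B\"ohm and Wilking have
conjectured (see \cite{Poljsak}) that among the Einstein manifolds of
positive scalar curvature and nonconstant sectional curvature, the
smallest angle is that of the Einstein product $S^m\times S^{m'}$, with
$m=\lfloor n/2\rfloor$ and $m'=\lceil n/2\rceil$.  We do not prove the
whole of this conjecture, but we reduce it to rational homology spheres.
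\begin{itemize}
\item[\textbf{(B)}] \emph{Let $\Ric=\rho g$ with $\rho>0$ and suppose that at every point
  \begin{equation}
    \label{eq:einstein}
    |R|^2\leq\frac{\rho^2}{2}\left(\frac{m}{m-1}+\frac{m'}{m'-1}\right)~.
  \end{equation}
  Then the universal cover of $M$ is a rational homology sphere, the
  Einstein product $S^m\times S^{m'}$ or, if $n=6$, the symmetric space
  $\CP^3$.}
\end{itemize}

To prove these statements we square a form to a curvature operator and
show that the square is longest when the form is decomposable.  This
resembles the problem, posed by Carlen, Lieb and Reuvers \cite{CLR} and
solved up to a constant factor by Christiansen \cite{Christiansen}, of
maximising the norm of a fermionic two-body density matrix.  Our
argument plays identities coming from anticommutation against the
positivity of the norms of irreducible components.  That idea is the one
behind the bound of Hastings and O'Donnell \cite{HO} for quartic
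elements of a Clifford algebra, which they obtain from the Lov\'asz
theta function.  Their bound gives another route to inequality
\eqref{eq:main} below, but it does not take the degree of the form into
account, as we must for (B).

We begin in Section~\ref{sec:algebra} with the algebra of curvature
operators and forms.  Section~\ref{sec:square} contains the estimate for
the square of a form.  In Section~\ref{sec:geometry} we deduce (A) and
(B), first for $n\geq6$ and then for $n=5$, where the pointwise estimate
is false and an integral formula takes its place.  Some remaining
questions are collected in Section~\ref{sec:conc}.

\section{Exterior algebra}
\label{sec:algebra}

Here we fix our conventions and recall the facts we shall need.  Those
on curvature can be found in \cite{Besse,BC} and those on
representations in \cite{Howe,Molev}.

\subsection{Curvature operators}
\label{sec:curvature}

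Let $V$ be an $n$-dimensional euclidean space with orthonormal basis
$e_i$, and let $N=\binom n2$.  A symmetric endomorphism $h$ of $V$
extends to a derivation $h\wedge\one$ of $\Lambda^2V$, and
$|h\wedge\one|^2=(n-2)|h|^2$ if $h$ is trace-free.  Every symmetric
endomorphism $R$ of $\Lambda^2V$ has an orthogonal decomposition
\begin{equation}
  \label{eq:decomp}
  R=\frac{\tr R}{N}\one+\frac1{n-2}\Ric^\circ\wedge\one+R^W+R^\Lambda~.
\end{equation}
Here $\Ric_{ik}=\sum_jR_{ijkj}$, a circle denotes the trace-free part,
$R^\Lambda$ is the totally skewsymmetric part, and the \textbf{Weyl
  part} $R^W$ has all its contractions equal to zero.  We call $R$ a
\textbf{curvature operator} if $R^\Lambda=0$.  The unit sphere has
$R=\one$, and $\scal=2\tr R$.

The round cones about $\one$ are dual to one another in pairs.  Namely,
for $0<d<N$,
\begin{equation}
  \label{eq:cone}
  \tr R\geq\sqrt d\,|R|\quad\text{and}\quad\tr G\geq\sqrt{N-d}\,|G|
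  \qquad\Longrightarrow\qquad\ip{R,G}\geq0~.
\end{equation}
Indeed, the hypotheses give
\begin{equation*}
  |R^\circ|^2\leq\frac{N-d}{Nd}(\tr R)^2\qquad\text{and}\qquad
  |G^\circ|^2\leq\frac{d}{N(N-d)}(\tr G)^2~,
\end{equation*}
whence $|R^\circ||G^\circ|\leq\tr R\tr G/N$.  If $R$ and $G$ are nonzero
and $\ip{R,G}=0$, then both hypotheses are equalities and $R^\circ$ is a
negative multiple of $G^\circ$.

\subsection{The square of a form}
\label{sec:forms}

Let $\varepsilon_i$ be exterior multiplication by $e_i$ on $\Lambda V$
and let $\iota_i$ be its adjoint.  For an increasing multi-index
$J=(j_1,\dots,j_r)$ we put
$\varepsilon_J=\varepsilon_{j_1}\cdots\varepsilon_{j_r}$ and
$\iota_J=\varepsilon_J^*$.  The \textbf{Weitzenb\"ock operator} of a
curvature operator $R$ is
\begin{equation*}
  \eK(R)=-\sum_{a,b}\ip{RX_a,X_b}X_aX_b
  =\sum_{i,k}\Ric_{ik}\varepsilon_i\iota_k
  -2\sum_{|J|=|L|=2}R_{JL}\,\varepsilon_J\iota_L~,
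\end{equation*}
where $X_a$ is an orthonormal basis of $\Lambda^2V\cong\fso(V)$, acting
by derivations.  It commutes with the Hodge star.

A unit $p$-form $\alpha$ defines symmetric endomorphisms $\gamma$ of $V$
and $P$ of $\Lambda^2V$ by
\begin{equation*}
  \gamma_{ik}=\ip{\iota_i\alpha,\iota_k\alpha}\qquad\text{and}\qquad
  P_{JL}=\ip{\iota_J\alpha,\iota_L\alpha}~.
\end{equation*}
Since $0\leq\gamma\leq1$ and $\tr\gamma=p$, we have
\begin{equation}
  \label{eq:gamma}
  |\gamma^\circ|^2\leq pq/n~,
\end{equation}
with equality precisely when $\gamma$ has rank $p$; that is, when
$\alpha$ is decomposable.  The Ricci contraction of $P$ is
$(p-1)\gamma$, so that by \eqref{eq:decomp}
\begin{equation}
  \label{eq:PW}
  |P^W|^2=|P|^2-|P^\Lambda|^2-\frac{(p-1)^2}{n-2}|\gamma^\circ|^2
  -\frac1N\binom p2^2~.
\end{equation}

We define the \textbf{square} of $\alpha$ by transposing $\eK$.  It is
the curvature operator $G$ such that
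$\ip{R,G}=\ip{\eK(R)\alpha,\alpha}$ for all curvature operators $R$.
Equivalently, it is the action operator of \cite{Wink} with its totally
skewsymmetric part removed.  Inserting \eqref{eq:decomp} into $\eK$ we
find
\begin{equation}
  \label{eq:G}
  G=\frac{pq}N\one+\frac{q-p}{n-2}\gamma^\circ\wedge\one-2P^W~,
\end{equation}
whence $\tr G=pq$ and
\begin{equation}
  \label{eq:Gnorm}
  |G|^2=\frac{p^2q^2}N+\frac{(q-p)^2}{n-2}|\gamma^\circ|^2+4|P^W|^2~.
\end{equation}
If $\alpha$ is the volume form of a subspace $U$, then $P$ and $G$ are
the orthogonal projections onto $\Lambda^2U$ and $U\wedge U^\perp$,
respectively.  In this case $|G|^2=pq$ and $|P^W|^2$ equals
\begin{equation*}
  w_p:=\frac{p(p-1)q(q-1)}{2(n-1)(n-2)}~.
\end{equation*}

\subsection{Three copies of the exterior algebra}
\label{sec:gl3}

On $\Lambda(V\oplus V\oplus V)$ we have three sets of operators
$\varepsilon_i^{(a)},\iota_i^{(a)}$, for $a=1,2,3$.  The operators
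\begin{equation*}
  E_{ab}=\sum_i\varepsilon_i^{(a)}\iota_i^{(b)}
\end{equation*}
define a representation of $\fgl_3$ with $E_{ab}^*=E_{ba}$.  Its
isotypic components are therefore mutually orthogonal, and their highest
weights obey $n\geq\lambda_1\geq\lambda_2\geq\lambda_3\geq0$.

Let $\psi\neq0$ lie in the component of highest weight $\lambda$ and
satisfy $E_{12}\psi=0$, $E_{11}\psi=\mu_1\psi$ and $E_{22}\psi=\mu_2\psi$.
The branching rule says that
$\lambda_1\geq\mu_1\geq\lambda_2\geq\mu_2\geq\lambda_3$, and the
Gelfand--Tsetlin formulae \cite[\S2]{Molev} give
\begin{equation}
  \label{eq:GT}
  \begin{aligned}
    |E_{13}\psi|^2&=\frac{(\lambda_1-\mu_1)(\mu_1-\lambda_2+1)(\mu_1-\lambda_3+2)}{\mu_1-\mu_2+2}\,|\psi|^2~,\\
    |E_{32}\psi|^2&=\frac{(\mu_2-\lambda_3)(\lambda_2-\mu_2+1)(\lambda_1-\mu_2+2)}{\mu_1-\mu_2+2}\,|\psi|^2~.
  \end{aligned}
\end{equation}
Both $E_{13}$ and $E_{32}$ preserve the kernel of $E_{12}$, and on this
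kernel they commute.

\section{The length of the square}
\label{sec:square}

The aim of this section is to show that every unit $p$-form obeys
\begin{equation}
  \label{eq:main}
  |G|^2\leq pq\qquad\text{if $n\geq6$,}
\end{equation}
and that for $p\neq q$ equality holds only for decomposable forms.  Since
$\alpha$ and $\star\alpha$ have the same square we may take $p\leq q$,
and there is nothing to prove for $p=1$.  For $p\geq3$ it is enough, by
\eqref{eq:gamma} and \eqref{eq:Gnorm}, to show that
\begin{equation}
  \label{eq:weyl}
  |P^W|^2\leq w_p~.
\end{equation}
We do this first for $p\geq4$ and leave the two remaining degrees to
Section~\ref{sec:low}.

\subsection{Three identities}
\label{sec:identities}

Let $W$ be a curvature operator with $W=W^W$.  For increasing
multi-indices $I$ and $K$ of lengths $r,s\leq2$ we define
\begin{equation*}
  W_{I,K}=\sum_{|J|=2-r}\ \sum_{|L|=2-s}W_{IJKL}\,\varepsilon_J\iota_L
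  \qquad\text{and}\qquad
  U_{rs}=\sum_{|I|=r}\ \sum_{|K|=s}|W_{I,K}\alpha|^2~.
\end{equation*}
Thus $U_{22}=|W|^2$, whereas
$U_{00}\geq\ip{W_{\emptyset,\emptyset}\alpha,\alpha}^2=\ip{W,P}^2$.

Let colons denote normal ordering, which moves every $\varepsilon$ to the
left of every $\iota$ as if they anticommuted.  Each use of
$\iota_j\varepsilon_{j'}=\delta_{jj'}-\varepsilon_{j'}\iota_j$ in the
middle of $W_{I,K}^*W_{I,K}$ either reorders two factors or adds an index
to $I$, so that
\begin{equation*}
  W_{I,K}^*W_{I,K}=\sum_{I'\supseteq I,\ |I'|\leq2}\nord{W_{I',K}^*W_{I',K}}~.
\end{equation*}
Let $D_{rs}$ be the sum of $\ip{\nord{W_{I,K}^*W_{I,K}}\alpha,\alpha}$
over $|I|=r$ and $|K|=s$.  Then
$U_{rs}=\sum_{r'}\binom{r'}rD_{r's}$ or, equivalently,
\begin{equation*}
  D_{2s}=U_{2s}~,\qquad D_{1s}=U_{1s}-2U_{2s}~,\qquad
  D_{0s}=U_{0s}-U_{1s}+U_{2s}~.
\end{equation*}
Now $W_{I,K}^*=W_{K,I}$ has the parity of $r+s$, and under normal
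ordering the two factors supercommute.  Hence
$D_{rs}=(-1)^{r+s}D_{sr}$.  Taking $(r,s)=(2,1)$, $(2,0)$ and $(1,0)$ in
turn, we obtain
\begin{equation}
  \label{eq:identities}
  \begin{aligned}
    U_{21}+U_{12}&=2U_{22}~,\\
    U_{02}-U_{20}&=U_{22}-U_{21}~,\\
    U_{10}+U_{01}-U_{11}&=U_{20}+U_{02}-U_{22}~.
  \end{aligned}
\end{equation}

\subsection{Nine components}
\label{sec:components}

Let $\Phi\in\Lambda(V\oplus V\oplus V)$ be the product of the volume form
of the first summand and of $\alpha$, placed in the third summand.  It is
annihilated by all $\varepsilon_i^{(1)}$ and $\iota_i^{(2)}$, and hence by
$E_{12}$, $E_{13}$ and $E_{32}$.  We put
\begin{equation*}
  \Psi=\sum_{|J|=|L|=2}W_{JL}\,\varepsilon_J^{(2)}\iota_L^{(1)}\Phi~.
\end{equation*}
This vector has weight $(n-2,2,p)$.  The components of $E_{12}\Psi$ are
contractions of $W$, whence $E_{12}\Psi=0$.  Applying
$e^{xE_{32}}e^{yE_{13}}$ to $\Psi$ has the effect of replacing
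$\varepsilon^{(2)}$ by $\varepsilon^{(2)}+x\varepsilon^{(3)}$ and
$\iota^{(1)}$ by $\iota^{(1)}-y\iota^{(3)}$.  The coefficient of
$x^{2-r}y^{2-s}$ in the result is the orthogonal sum of the vectors
$\pm\varepsilon_I^{(2)}\iota_K^{(1)}W_{I,K}^{(3)}\Phi$ with $|I|=r$ and
$|K|=s$.  Therefore
\begin{equation*}
  A_{rs}:=|E_{32}^{2-r}E_{13}^{2-s}\Psi|^2=\bigl((2-r)!\,(2-s)!\bigr)^2U_{rs}~.
\end{equation*}
Let $u,v$ be real numbers and put $z=(u+v-1)/4$.  The identities
\eqref{eq:identities} combine into
\begin{equation}
  \label{eq:master}
  |W|^2=uA_{21}+vA_{12}-\tfrac{2u-1}4A_{20}-\tfrac{2v-1}4A_{02}
  -4zA_{11}+z(A_{10}+A_{01})~.
\end{equation}

By the branching rule, $\Psi$ has at most nine isotypic components, with
highest weights $(n-l,\,p-k+l,\,k)$ for $k,l\in\{0,1,2\}$.  Accordingly
$A_{rs}=\sum_{k,l}A_{rs}^{kl}$, with nonnegative summands which vanish
unless $r\geq k$ and $s\geq l$.  With $\mu=(n-s,r)$, equation
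\eqref{eq:GT} becomes
\begin{equation}
  \label{eq:ratios}
  \begin{aligned}
    A_{r-1,s}^{kl}&=\frac{(r-k)(p-k+l-r+1)(n-l-r+2)}{n-r-s+2}\,A_{rs}^{kl}~,\\
    A_{r,s-1}^{kl}&=\frac{(s-l)(q+k-l-s+1)(n-k-s+2)}{n-r-s+2}\,A_{rs}^{kl}~.
  \end{aligned}
\end{equation}
For $p,q\geq4$ these express every $A_{rs}^{kl}$ as a multiple of
$A_{kl}^{kl}$.  The multiples which enter \eqref{eq:master} are those of
Table~\ref{tab:ratios}, together with their images under the symmetry
$(p,r,k)\leftrightarrow(q,s,l)$.

\begin{table}[h!]
  \centering
  \renewcommand{\arraystretch}{1.6}
  \begin{tabular}{|>{$}c<{$}|*{5}{>{$}c<{$}|}}
    \hline
    (k,l) & A_{10} & A_{20} & A_{11} & A_{21} & A_{12}\\
    \hline
    (2,1) & 0 & 0 & 0 & 1 & 0\\
    (2,0) & 0 & 1 & 0 & \frac1{q+2} & 0\\
    (1,1) & 0 & 0 & 1 & \frac1{p-1} & \frac1{q-1}\\
    (1,0) & 1 & \frac1{p-2} & \frac1{q+1} & \frac{n-1}{n(p-2)(q+1)} & \frac1{2q(q+1)}\\
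    (0,0) & \frac1p & \frac1{2p(p-1)} & \frac n{(n+1)pq} & \frac{n-1}{2(n+1)pq(p-1)} & \frac{n-1}{2(n+1)pq(q-1)}\\[4pt]
    \hline
  \end{tabular}
  \vspace{8pt}
  \caption{The ratios $A_{rs}^{kl}/A_{kl}^{kl}$ given by \eqref{eq:ratios}.}
  \label{tab:ratios}
\end{table}

\subsection{Degrees four and higher}
\label{sec:high}

Let $p,q\geq4$.  We choose $u$ and $v$ such that
\begin{equation}
  \label{eq:choice}
  0\leq u\leq\frac{q+2}{2q}~,\qquad0\leq v\leq\frac{p+2}{2p}~,\qquad
  \frac{p-2}{p-1}u+\frac{q-2}{q-1}v=1~.
\end{equation}
This is possible provided that the last expression is at least $1$ when
$u$ and $v$ take their largest values.  That condition reads
\begin{equation*}
  \frac p{p-1}(q+2)+\frac q{q-1}(p+2)\leq2n~,
\end{equation*}
and it holds because the left-hand side is at most $\frac43(n+4)$ and
$n\geq8$.  The last equation in \eqref{eq:choice} can be rewritten as
$4z=\frac u{p-1}+\frac v{q-1}$, so that $z\geq0$.

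Equation \eqref{eq:master} now takes the form
$|W|^2=\sum_{k,l}c_{kl}A_{kl}^{kl}$, and we read off the coefficients from
the table.  We have $c_{22}=c_{11}=0$, $c_{21}=u\geq0$ and
\begin{equation*}
  c_{20}=\frac u{q+2}-\frac{2u-1}4=\frac{q+2-2qu}{4(q+2)}\geq0~.
\end{equation*}
The next coefficient is
\begin{equation*}
  c_{10}=\frac1{p-2}\left(\frac{(n-1)u}{n(q+1)}-\frac{2u-1}4\right)
  +\frac v{2q(q+1)}+\frac{q-3}{q+1}z~.
\end{equation*}
Since $(n-1)(q+2)\geq n(q+1)$, the term in parentheses is at least
$c_{20}$, whence $c_{10}\geq0$.  By symmetry $c_{12}$, $c_{02}$ and
$c_{01}$ are nonnegative as well.  Finally,
\begin{align*}
  c_{00}&=\frac{(n-2)z}{pq}-\frac{2u-1}{8p(p-1)}-\frac{2v-1}{8q(q-1)}\\
  &=\frac1{4pq}\left(\frac{p-2}{p-1}u+\frac{q-2}{q-1}v\right)
  +\frac1{8p(p-1)}+\frac1{8q(q-1)}=\frac1{16w_p}~.
\end{align*}
As $A_{00}^{00}=A_{00}=16U_{00}$, we conclude that
$w_p|W|^2\geq U_{00}\geq\ip{W,P}^2$.  Taking $W=P^W$ proves
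\eqref{eq:weyl}.

\subsection{Degrees two and three}
\label{sec:low}

Let $p=3$ and $n\geq6$.  Then
$P=\sum_i\iota_i\alpha\otimes\iota_i\alpha$ has the same nonzero
eigenvalues as $\gamma$, and \eqref{eq:PW} gives
\begin{equation*}
  |P^W|^2=\frac{n-6}{n-2}|\gamma^\circ|^2-|P^\Lambda|^2+\frac9n-\frac9N~.
\end{equation*}
Decomposable forms maximise $|\gamma^\circ|$ and have $P^\Lambda=0$, so
\eqref{eq:weyl} holds again.

Now let $p=2$ and $n\geq5$.  We write
$\alpha=\sum_ia_i\,e_{2i-1}\wedge e_{2i}$ and put
\begin{equation*}
  t=|\alpha\wedge\alpha|^2=4\sum_{i<j}a_i^2a_j^2~.
\end{equation*}
This vanishes only for decomposable forms.  It is at most $1$ if $n=5$
and at most $\frac43$ if $n=6,7$.  Since $P=\alpha\otimes\alpha$, we have
$|P|^2=1$, $|P^\Lambda|^2=t/6$ and $|\gamma|^2=2-t$.  Equations
\eqref{eq:PW} and \eqref{eq:Gnorm} then yield
\begin{equation}
  \label{eq:two}
  |P^W|^2=w_2+\frac{8-n}{6(n-2)}t\qquad\text{and}\qquad
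  |G|^2=pq-\left(n-\tfrac{16}3\right)t~.
\end{equation}
This completes the proof of \eqref{eq:main} and of its equality case.
We also see that \eqref{eq:weyl} holds for $p=2$ when $n\geq8$, whereas
$|P^W|^2\leq\frac{32}{45}$ when $n=6,7$.

\section{Weakly pinched manifolds}
\label{sec:geometry}

We can now prove (A) and (B).  The Bochner formula says that a harmonic
form on $M$ satisfies $\nabla^*\nabla\alpha+\eK(R)\alpha=0$.  Hence if
$\ip{\eK(R)\alpha,\alpha}\geq0$ everywhere, then $\alpha$ is parallel and
$\ip{\eK(R)\alpha,\alpha}=0$.  The borderline cases will turn out to be
locally symmetric, so we identify these first.

\subsection{Symmetric spaces}
\label{sec:symmetric}

We claim that for $n\geq6$ the only simply-connected symmetric spaces
with $\Ric=\rho g$, $\rho>0$, which give equality in \eqref{eq:einstein}
are $S^m\times S^{m'}$ and $\CP^3$.  Equality means that
$\nu:=4|R|^2/\rho^2$ takes the value
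\begin{equation}
  \label{eq:nu}
  \nu=4+\frac2{m-1}+\frac2{m'-1}\in(4,6]~.
\end{equation}
The quantity $\nu$ is additive over the irreducible factors.  Consider a
factor of dimension $k$ whose isotropy algebra has dimension $h$.  Its
curvature operator has trace $k\rho/2$ and rank $h$, so it contributes at
least
\begin{equation*}
  \frac{k^2}h\geq2+\frac2{k-1}~,
\end{equation*}
where equality holds only for the sphere.  Three or more factors would
give $\nu>6$.  If there are two, the strict convexity of $1/(k-1)$ forces
them to be $S^m$ and $S^{m'}$.

An irreducible space must have $h\geq n^2/6$, and in Cartan's list
\cite{Besse} this leaves only the spheres and the complex and
quaternionic projective spaces.  Indeed, the inequality fails for the
grassmannians of rank at least two.  All the remaining spaces have
$h\leq9n/4$, which excludes them for $n\geq14$, and those with
$6\leq n\leq13$ have $h\leq n$ and $n\geq8$.  For $S^n$, $\CP^k$ and
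$\HP^k$ the values of $\nu$ are, respectively,
\begin{equation*}
  \frac{2n}{n-1}~,\qquad\frac{8k}{k+1}\qquad\text{and}\qquad
  \frac{4k(5k+1)}{(k+2)^2}~.
\end{equation*}
In dimension $n\geq6$ these lie in $(4,6]$ only for $\CP^3$ and $\HP^2$.
The former satisfies \eqref{eq:nu}.  The latter has $\nu=\frac{11}2$
instead of $\frac{16}3$, which proves the claim.

\subsection{Statement (A) for $n\geq6$}
\label{sec:A}

Passing to a double cover, we may assume that $M$ is oriented.  By
Poincar\'e duality only the degrees $k\leq n/2$ matter.  It is in fact
enough to treat $k=p$.  Indeed, $d_k<d_p$ for $p<k\leq n/2$, so
\eqref{eq:pinch} implies the same condition in degree $k$ and is violated
by $S^k\times S^{n-k}$.

Suppose then that $M$ is not flat and that $\alpha\neq0$ is a harmonic
$p$-form.  Since $N-d_p=pq=\tr G$, inequality \eqref{eq:main} says that
the square of a unit $p$-form obeys $\tr G\geq\sqrt{N-d_p}\,|G|$.  By
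\eqref{eq:pinch} and \eqref{eq:cone}, $\eK(R)$ is nonnegative on
$p$-forms.  Thus $\alpha$ is parallel and we may take it to have unit
length.  Its square $G$ is parallel too, and $\ip{R,G}=0$.  At the points
where $R\neq0$ the equality case of \eqref{eq:cone} shows that
$|G|^2=pq$ and that $R^\circ$ is a negative multiple of $G^\circ$.
Therefore
\begin{equation}
  \label{eq:equality}
  R=f(\one-G)
\end{equation}
for some function $f\geq0$.

If $p\neq q$, then $\alpha$ is decomposable.  Hence $M$ is locally a
product of manifolds of dimensions $p$ and $q$, and by
\eqref{eq:equality} every plane tangent to a factor has curvature $f$.
Since $q\geq3$, Schur's lemma applied to the second factor shows that $f$
is constant, as required.

If $p=q$, then \eqref{eq:G} and \eqref{eq:equality} show that $M$ is
Einstein, so that $f$ is again constant and $R$ is parallel.  Equality in
\eqref{eq:pinch} is now the same as \eqref{eq:nu}.  As $\CP^3$ has no
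nonzero parallel $3$-form, Section~\ref{sec:symmetric} shows that the
universal cover is $S^p\times S^p$.

\subsection{Statement (B) for $n\geq6$}
\label{sec:B}

The universal cover is compact by Myers' theorem, so we may assume that
$M$ is simply-connected.  We write $R=\kappa\one+W$ with
$\kappa=\rho/(n-1)$, and for $2\leq p\leq m$ we put
\begin{equation*}
  \tau_p=\frac{p^2q^2}{4w_p}
  =\binom{n-1}2\left(1+\frac{n-1}{(p-1)(q-1)}\right)~.
\end{equation*}
These numbers decrease with $p$, and \eqref{eq:einstein} is equivalent to
$|W|^2\leq\tau_m\kappa^2$.  By \eqref{eq:G} a unit $p$-form satisfies
\begin{equation}
  \label{eq:chain}
  \ip{\eK(R)\alpha,\alpha}=pq\kappa-2\ip{W,P^W}
  \geq\kappa\left(pq-2\sqrt{\tau_m}\,|P^W|\right)~.
\end{equation}
The right-hand side is nonnegative whenever \eqref{eq:weyl} holds.  This
leaves only $p=2$ in dimensions $6$ and $7$, where $\tau_m$ is
$\frac{45}2$ and $30$, respectively.  There $|P^W|^2\leq\frac{32}{45}$,
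so $4\tau_m|P^W|^2$ is at most $64$ and $\frac{256}3$, while $p^2q^2$ is
$64$ and $100$.  Thus the right-hand side is nonnegative in these cases
as well.

If $M$ is not a rational homology sphere, it carries a nonzero harmonic
$p$-form with $2\leq p\leq m$.  This form is parallel and both sides of
\eqref{eq:chain} vanish.  It follows that $|W|^2=\tau_m\kappa^2$ and that
$W$ is a positive multiple of the parallel tensor $P^W$.  Hence $M$ is a
symmetric space giving equality in \eqref{eq:einstein}, and
Section~\ref{sec:symmetric} finishes the proof.

\subsection{Dimension five}
\label{sec:five}

For $p=1$ the proof in Section~\ref{sec:A} applies unchanged.  For $p=2$,
however, equation \eqref{eq:two} gives $|G|^2=6+t/3$, so that
\eqref{eq:main} fails for every form which is not decomposable.  We make
up for this by using that $\alpha\wedge\alpha$ is closed.

Let $M$ be oriented, let $\alpha\neq0$ be a harmonic $2$-form and let
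$\xi=\star(\alpha\wedge\alpha)$.  This vector field is divergence-free,
and integrating by parts we obtain
\begin{equation*}
  \int_M\Ric(\xi,\xi)=-\int_M\tr(\nabla\xi\circ\nabla\xi)
  \leq\int_M|\nabla\xi|^2\leq4\int_M|\alpha|^2|\nabla\alpha|^2~.
\end{equation*}
The last step uses that $|\alpha\wedge\beta|\leq|\alpha||\beta|$ for
$2$-forms in dimension five, as one sees by restricting them to the
hyperplane which supports $\alpha\wedge\beta$.  On the other hand,
pairing the Bochner formula with $|\alpha|^2\alpha$ gives
\begin{equation*}
  \int_M\left(|\alpha|^2|\nabla\alpha|^2+\tfrac12\bigl|d|\alpha|^2\bigr|^2
    +|\alpha|^2\ip{\eK(R)\alpha,\alpha}\right)=0~.
\end{equation*}
Together these imply that
\begin{equation}
  \label{eq:five}
  \int_M\left(|\alpha|^2\ip{\eK(R)\alpha,\alpha}+\tfrac14\Ric(\xi,\xi)\right)\leq0~.
\end{equation}

At a point where $\alpha\neq0$, let $G$, $P$ and $t$ refer to
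$\alpha/|\alpha|$.  Let $e$ be a unit vector in the kernel of $\alpha$,
so that $\xi$ is a multiple of $e$, and let $\Pi$ be the orthogonal
projection onto $e\wedge V$.  The integrand in \eqref{eq:five} is
$|\alpha|^4\ip{R,H}$, where $H=G+\frac t4\Pi$.  Since
$\tr\Pi=|\Pi|^2=4$ and $\ip{G,\Pi}=\sum_j|\iota_j\alpha|^2/|\alpha|^2=2$,
we find
\begin{equation*}
  \tr H=6+t\qquad\text{and}\qquad(\tr H)^2-6|H|^2=4t-\tfrac12t^2~.
\end{equation*}
Recall that $0\leq t\leq1$.  Under the hypothesis of (A), it follows from
\eqref{eq:cone} that $\ip{R,H}\geq0$, with strict inequality unless $t=0$
or $R=0$.  The same is true under the hypothesis of (B), since then
$|W|^2\leq18\kappa^2$ and $|P^W|^2=\frac12+\frac t6$, so that
\begin{equation*}
  \ip{R,H}=(6+t)\kappa-2\ip{W,P^W}\geq\kappa\left(6+t-\sqrt{36+12t}\right)~.
\end{equation*}

In either case the integrand in \eqref{eq:five} vanishes identically, and
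at each point $\xi=0$ or $R=0$.  Thus $\ip{\eK(R)\alpha,\alpha}=0$
everywhere, $\alpha$ is parallel and, unless $M$ is flat, it is
decomposable.  For (A) we arrive at \eqref{eq:equality} and conclude as
before.  For (B), the universal cover is a product of Einstein manifolds
of dimensions two and three, and is therefore $S^2\times S^3$.  This
completes the proofs of (A) and (B).

\section{Conclusion}
\label{sec:conc}

We have shown that, as the angle between the curvature operator and the
identity is allowed to open, the Betti numbers appear one degree at a
time, and each appears first on a product of two round spheres.  For
$n\geq6$ the reason is that decomposable forms have the longest squares.
Several questions remain.
\begin{itemize}
\item \emph{Rational homology spheres.}  Harmonic forms do not
  distinguish these from the sphere, so the remaining case of the
  B\"ohm--Wilking conjecture is beyond the present method.
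\item \emph{Torsion.}  We do not know whether strict inequality in
  \eqref{eq:pinch} forces the homology in degrees $p,\dots,n-p$ to vanish
  over every field.
\item \emph{Integral pinching.}  For $n\geq6$, inequality \eqref{eq:main}
  bounds the trace-free part of $\eK(R)$ on $p$-forms by
  $(pq\,d_p/N)^{1/2}|R^\circ|$.  By the integral Bochner theorem of
  \cite{BC}, it follows that $b_p(M)=0$ if
  \begin{equation*}
    \|R^\circ\|_{L^{n/2}}<\tfrac12\left(\frac{pq}{Nd_p}\right)^{1/2}Y(M,[g])~,
  \end{equation*}
  where $Y$ is the Yamabe constant, provided that $1\leq p\leq(n-3)/2$ or
  $p=n/2$.  Does this persist for $p=(n-1)/2$?
\end{itemize}

\begin{thebibliography}{99}
\bibitem{Besse} A.~L. Besse, \emph{Einstein manifolds}, Springer, 1987.
\bibitem{BC} V.~Bour and G.~Carron, ``Optimal integral pinching results,'' \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} \textbf{48} (2015), arXiv:1203.0384.
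\bibitem{CLR} E.~A. Carlen, E.~H. Lieb and R.~Reuvers, ``Entropy and entanglement bounds for reduced density matrices of fermionic states,'' arXiv:1403.3816.
\bibitem{Christiansen} M.~R. Christiansen, ``Hilbert--Schmidt estimates for fermionic 2-body operators,'' arXiv:2305.00834.
\bibitem{GM} S.~Gallot and D.~Meyer, ``Op\'erateur de courbure et laplacien des formes diff\'erentielles d'une vari\'et\'e riemannienne,'' \emph{J. Math. Pures Appl.} \textbf{54} (1975) 259--284.
\bibitem{Gursky} M.~J. Gursky, ``The Weyl functional, de Rham cohomology, and K\"ahler--Einstein metrics,'' \emph{Ann. of Math.} \textbf{148} (1998) 315--337.
\bibitem{HO} M.~B. Hastings and R.~O'Donnell, ``Optimizing strongly interacting fermionic Hamiltonians,'' arXiv:2110.10701.
\bibitem{Howe} R.~Howe, ``Remarks on classical invariant theory,'' \emph{Trans. Amer. Math. Soc.} \textbf{313} (1989) 539--570.
\bibitem{Huisken} G.~Huisken, ``Ricci deformation of the metric on a Riemannian manifold,'' \emph{J. Differential Geom.} \textbf{21} (1985) 47--62.
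\bibitem{Margerin} C.~Margerin, ``A sharp characterization of the smooth 4-sphere in curvature terms,'' \emph{Comm. Anal. Geom.} \textbf{6} (1998) 21--65.
\bibitem{Molev} A.~I. Molev, ``Gelfand--Tsetlin bases for classical Lie algebras,'' in \emph{Handbook of Algebra}, vol.~4, Elsevier, 2006.
\bibitem{PW} P.~Petersen and M.~Wink, ``New curvature conditions for the Bochner technique,'' \emph{Invent. Math.} \textbf{224} (2021) 33--54.
\bibitem{Poljsak} K.~Poljsak, ``Towards finding the second best Einstein metric in low dimensions,'' preprint.
\bibitem{Wink} M.~Wink, ``A Thorpe trick for the Bochner technique,'' arXiv:2609.11653.
\end{thebibliography}

\end{document}
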